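# Take Another Lap: Unfolding Orthogonal Polyhedra of Every Genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** An unfolding of a polyhedron cuts its surface so that it lies flat, in one piece and without overlap. A polyhedron is orthogonal if its faces are perpendicular to the coordinate axes. Orthogonal polyhedra were known to unfold when their genus is at most 2, and the case of genus 3 and beyond was left open.

We prove that every orthogonal polyhedron unfolds, whatever its genus. We first reduce the problem to drawing one simple curve that visits the whole surface and turns alternately left and right. We then grow such a curve by splicing into it laps around rings of faces, at an exponential cost. Finally, a recursive schedule lowers this cost: for a polyhedron with $n$ vertices, all cuts can follow its grid refined by a factor $n^{O(\log n)}$.

## 1 Introduction

A cardboard box can be slit along a few edges and pressed flat. The resulting *unfolding* is a single piece of material from which the box can be folded again. If cuts may cross faces, every convex polyhedron has an unfolding without overlap (see [8]). Whether every closed polyhedron has one is a long-standing question [1, 8].

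The main test class for this question is that of *orthogonal* polyhedra, which includes the surfaces of solids built from cubes. Cutting along their edges is not always enough [2]. One therefore slices the surface by the axis-perpendicular planes through its $n$ vertices, divides each resulting rectangle into $k\times k$ smaller ones, and cuts along this finer grid. The parameter $k$ is called the *refinement*.

Damian, Flatland and O'Rourke [6] proved that every orthogonal polyhedron of genus 0 unfolds, with refinement $2^{O(n)}$. Damian, Demaine and Flatland [4] lowered the refinement to $O(n^2)$, and Chang and Yen [3] to $O(n)$. Damian, Demaine, Flatland and O'Rourke [5] then extended the linear bound to genus at most 2.

These algorithms send a spiral path through a tree of rings of faces, and the path has to turn back at the leaves. Handles create special leaves where it cannot do so. The algorithm of [5] accommodates two such leaves, and its authors leave genus 3 and beyond open, as requiring new techniques. To our knowledge, only special classes have been unfolded in higher genus (see [9]), and existence in general was open even with no bound on the refinement.

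**Our results.** We settle this problem for all genera. Section 2 defines two families of bands on the surface and the routings that they carry. We show that a routing whose turns alternate yields an unfolding (Theorem 3, Section 3). We then build such a routing on every orthogonal polyhedron, which proves that all of them unfold (Theorem 6, Section 4). Finally, we show that refinement $n^{O(\log n)}$ suffices, with constants independent of the genus (Theorem 10, Section 5). If cuts in arbitrary directions are allowed, the unfolding can be made a simple polygon, which does not even touch itself. The proofs use no result from the literature.

**Origin of the method.** The plan comes from the work of Demaine et al. [7] on oritatami, a model of molecular folding. They upscale a shape and cover it with one self-avoiding routing, extended by splicing in detours, while an orientation invariant keeps the routing foldable. Here refinement plays the role of upscaling, and the invariant keeps the routing unfoldable.

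Our detour is a lap around a ring of faces. One such lap would cut every other strand that crosses the ring, so we splice a lap into all these strands at once. This operation is a power of a Dehn twist. Twisting along two transverse families of curves is familiar from the constructions of Thurston [11] and Penner [10], and spirals that flatten into staircases are due to [6].

Note that for genus at most 2 the linear refinement of [3, 5] remains better than ours. We do not know whether polynomial refinement suffices for all genera.

## 2 Definitions

### 2.1 Polyhedra, refinement and unfolding

An *orthogonal polyhedron* is given by its surface $S$: a connected closed 2-manifold in $\mathbb R^3$ that is a finite union of axis-parallel rectangles. Left and right always refer to $S$ as seen from outside.

Let $n$ be the number of vertices of $S$. The axis-perpendicular planes through the vertices cut $S$ into $O(n^3)$ rectangles, called *cells*. Their sides are the *grid edges*. As $S$ is a manifold, each grid edge is a side of exactly two cells, and the cells around each corner form a single cycle. A cell is an *$x$-cell*, a *$y$-cell* or a *$z$-cell* according to the axis perpendicular to it.

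Divide each cell into $k\times k$ congruent rectangles, called *tiles*. Two tiles are adjacent if they share a side. A spanning tree of the adjacency graph determines a layout of the tiles in the plane: place them outer side up, and glue them along the edges of the tree. The tree is a *grid unfolding with refinement $k$* if the tiles have pairwise disjoint interiors in this layout.

### 2.2 Weaves and routings

All curves and regions below are piecewise linear. A *band* is a closed annulus in $S$, and its two boundary circles are its *rims*.

A *weave* $(A,B)$ consists of two finite nonempty families of bands such that:

- bands of the same family are disjoint;
- bands of different families meet in finitely many disjoint quadrilaterals, called *crossings*, each of which runs from rim to rim in both bands;
- every band contains a crossing.

The crossings cut each band into strips, called *rungs*. We speak of $A$-rungs and $B$-rungs. Each of the two ends of a $B$-rung lies on a rim of a band of $A$, and vice versa. A weave is *connected* if the union of its bands is connected.

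**Routings.** An *$A$-routing* is a nonempty finite family of disjoint simple closed curves, each made of arcs of two kinds, in alternation:

1. arcs that run through a $B$-rung from one end to the other;
2. arcs that cross a band of $A$ from one rim to the other, by any course inside that band.

Its *size* is the number of arcs of the first kind, which equals the number of arcs of the second kind. A *$B$-routing* is defined symmetrically. For instance, the central circle of a band of $B$ is an $A$-routing.

A thin neighborhood of a routing is a family of bands, one for each curve. We denote this family by the same letter as the routing.

**Observation 1.** *Let $C$ be an $A$-routing of $(A,B)$, of size $w$, that meets every band of $A$. Then $(A,C)$ is a weave with $w$ crossings. Every $A$-routing of $(A,C)$ is an $A$-routing of $(A,B)$ of the same size.*

Indeed, the crossings of $(A,C)$ are the thickened arcs of the second kind, and every $C$-rung runs through a $B$-rung from end to end.

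**Zigzags.** Suppose that a routing meets the rungs of both families only in arcs from end to end, and meets the crossings only in arcs joining two distinct sides. An arc joining adjacent sides of a crossing is a *turn*. The routing is a *zigzag* if, for one of the two families, every turn out of a rung of that family is a left turn.

Walking a turn backwards exchanges left and right, so every turn out of a rung of the other family is then a right turn. The family being followed changes exactly at the turns. Hence left and right turns alternate along a zigzag.

### 2.3 The weave of a polyhedron

Every $x$-cell and every $z$-cell has two opposite sides parallel to the $y$-axis, and a $y$-cell has none. Such sides therefore link the $x$-cells and $z$-cells into closed rings. Let $A$ consist of the middle thirds of these rings, taken in the $y$-direction. In the same way, the sides parallel to the $x$-axis link the $y$-cells and $z$-cells into rings. Let $B$ consist of their middle thirds.

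Every ring contains a $z$-cell, since otherwise it would run straight along the $z$-axis and never close. Thus $(A,B)$ is a weave, with one crossing at the center of each $z$-cell. We call it the *standard weave* of $S$. It has $O(n^3)$ crossings.

**Lemma 2.** *The standard weave is connected.*

The proof is in Appendix A.

## 3 Unfolding along a zigzag

**Theorem 3.** *Suppose that the standard weave carries a zigzag made of a single curve, which runs through every rung at least once and at most $m$ times. Then:*

*(a) $S$ has a grid unfolding with refinement $3(m+1)^2$;*

*(b) $S$ can be cut along $O(mn^3)$ straight segments and unfolded into a simple polygon.*

Draw the arcs in each rung parallel to its sides. The grid edges then cut the curve into *passes*, each of which crosses one cell between two distinct sides. Open the curve at a grid edge, and let $\pi_1,\dots,\pi_t$ be the passes in order.

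Lay out in the plane a full copy $F_i$ of the cell of $\pi_i$, outer side up. Glue $F_{i+1}$ to $F_i$ along the side where the curve leaves $F_i$. The turns alternate, so after a rotation of the plane each $F_{i+1}$ is glued to the right side or to the top side of $F_i$. In particular, both coordinates of the lower left corner of $F_i$ are nondecreasing in $i$.

If $F_{i+1}$ is to the right of $F_i$, all later copies therefore lie to the right of $F_i$. If it is above $F_i$, they all lie above $F_i$. So the copies form a staircase and have pairwise disjoint interiors.

It remains to share each cell among its passes. Every cell has at least one pass, and the passes are disjoint. We can thus give each pass a connected region of its cell, and keep only that region in $F_i$. Appendix B constructs the regions for (a) and (b).

## 4 Unfolding every genus with exponential refinement

### 4.1 Splicing laps into a routing

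The following lemma is our only way of extending a routing. It also holds with $A$ and $B$ exchanged.

**Lemma 4 (Key topological lemma).** *Let $(A,B)$ be a weave with $v$ crossings, and let $C$ be an $A$-routing of size $w$. The arcs of $C$ inside the bands of $A$ can be redrawn, each keeping its two endpoints, so that the result $\operatorname{wind}_A(C)$ has the following properties.*

1. *It consists of disjoint simple closed curves, one for each curve of $C$.*
2. *Each redrawn arc runs through every rung of its band.*
3. *It is a zigzag.*
4. *It is a $B$-routing of size at most $3vw$.*

*Proof.* Consider a band $a\in A$ met by $C$. Identify $a$ with $(\mathbb R/\mathbb Z)\times[0,1]$ so that each crossing is the product of an interval with $[0,1]$. Choose the first coordinate to increase towards the left of someone walking from rim $0$ to rim $1$.

Lift the $j$ arcs of $C$ in $a$ to $\mathbb R\times[0,1]$. As they are disjoint, we may choose the lifts so that the $i$-th one joins $(p_i,0)$ to $(q_i,1)$, where
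$$p_1<\dots<p_j<p_1+1 \qquad\text{and}\qquad q_1<\dots<q_j<q_1+1 .$$
Any two of the numbers $q_i-p_i$ differ by less than $1$. Adding one suitable integer to all the $q_i$, we obtain
$$1<q_i-p_i<3\qquad\text{for all } i.$$
This does not move any endpoint in $a$. Replace the $i$-th arc by the projection of the straight segment from $(p_i,0)$ to $(q_i,1)$.

The endpoints of these segments and of their integer translates come in the same order on both boundary lines. So the new arcs are simple and disjoint. They join the same pairs of points as the old ones, which proves (1).

Each new arc starts and ends in a crossing, and makes more than one and fewer than three laps around $a$. It thus runs through each rung of $a$ at least once and at most three times. This proves (2).

An arc that enters $a$ through rim $0$ turns towards increasing first coordinate, which is to its left. Walked backwards, it enters through rim $1$ and turns towards decreasing first coordinate, which is again to its left. It goes straight through all intermediate crossings. So every turn out of a $B$-rung is a left turn, which proves (3).

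For (4), consider a band $b\in B$. The new curves meet $b$ in pieces of two types.

- A straight passage through a crossing, from one $A$-rung to the next. It joins the two rims of $b$.
- An arc through a rung of $b$, prolonged by a turn at each end. Walking from the middle of this arc in either direction, we leave $b$ to our left. The two directions are opposite, so we reach the two different rims of $b$.

Outside the bands of $B$, the curves consist of arcs through $A$-rungs. They therefore form a $B$-routing. A band has at most $v$ rungs, so each of the $w$ redrawn arcs contributes at most $3v$ to its size. ∎

For example, the standard weave of a cube has one band in each family. The central circle of the band of $B$ crosses the band of $A$ twice. Winding turns these two arcs into two interleaved helices, like the threads of a double-threaded screw.

**Corollary 5.** *Let the standard weave have $v$ crossings. If it has an $A$-routing of size $w$, made of a single curve that meets every band of $A$, then Theorem 3 applies with $m=9v^2w$.*

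*Proof.* Let $C$ be this routing. Then $C_1=\operatorname{wind}_A(C)$ is a single curve that runs through every $A$-rung. It is a $B$-routing of size at most $3vw$, and it meets every band of $B$.

Hence $C_2=\operatorname{wind}_B(C_1)$ is a zigzag made of a single curve, and it runs through every $B$-rung. It has at most $9v^2w$ arcs in $B$-rungs. Its arcs in $A$-rungs are those of $C_1$. ∎

### 4.2 The incremental algorithm

**Theorem 6.** *Every orthogonal polyhedron has a grid unfolding.*

*Proof.* Start from the central circle $C$ of a band of $B$ in the standard weave. Repeatedly replace $C$ by $\operatorname{wind}_B(\operatorname{wind}_A(C))$. By Lemma 4, $C$ remains an $A$-routing made of a single curve.

Let $U$ be the set of bands of $A$ met by $C$ before one such step. After the first winding, the curve meets every band of $B$ that crosses a band of $U$. After the second, it meets every band of $A$ that crosses one of those, and in particular every band of $U$.

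The weave is connected by Lemma 2, so $U$ grows strictly until it equals $A$. Corollary 5 and Theorem 3 conclude. ∎

There are at most $v$ steps, and each multiplies the size by at most $9v^2$. The refinement obtained in this way is $2^{O(v\log v)}$.

## 5 Unfolding every genus with quasi-polynomial refinement

We now replace the linear number of steps by a logarithmic one. Each step builds a routing with at most half as many curves as $A$ has bands, and uses these curves as the bands of a new weave. We first thin the weave, so that its number of crossings does not compound from one step to the next.

### 5.1 Thinning a weave

**Lemma 7.** *Let $(A,B)$ be a connected weave with $|A|=r$. It has an $A$-routing $B_0$ of size at most $2r^2$ that meets every band of $A$ and such that the weave $(A,B_0)$ is connected.*

*Proof.* The multigraph whose vertices are the bands of $A$ and whose edges are the $B$-rungs is connected. Select the rungs of a spanning tree, or any one rung if $r=1$. At most $r$ rungs are selected.

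Define a directed graph $H$ on the $2r$ rims of $A$ as follows. Consider a $B$-rung together with a direction of travel, leading from a rim $\rho$ to a rim $\rho'$. It gives an edge of $H$ from $\rho$ to the other rim of the band containing $\rho'$.

Following a band of $B$ in either direction gives a closed walk in $H$. So every edge of $H$ lies on a simple directed cycle, of length at most $2r$. Choose one such cycle through each selected rung.

In each $B$-rung, draw one arc from end to end for each time the rung is used by a chosen cycle, all these arcs being parallel. This gives at most $2r^2$ arcs. Whenever a cycle arrives at one rim of a band, it departs from the other. The two rims of each band thus carry equally many arc ends.

Join these ends across the band by disjoint arcs, in cyclic order. The result is an $A$-routing $B_0$. It runs through all selected rungs, so it meets every band of $A$ and $(A,B_0)$ is connected. ∎

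### 5.2 The recursive algorithm

By Observation 1, any $A$-routing that meets all bands of $A$ can serve as the second family of a weave. The algorithm uses this twice.

> **Algorithm 1.** Route$(A,B)$, for a connected weave $(A,B)$.
>
> 1. Compute the routing $B_0$ of Lemma 7. If $|A|=1$, return one curve of $B_0$.
> 2. Call two bands of $A$ *neighbors* if some band of $B_0$ crosses both. Take a spanning tree of this graph, color it properly with two colors, and let $D$ be a smallest color class.
> 3. In the weave $(A,B_0)$, let $C_D$ consist of the central circles of the bands of $D$. Set $B_1=\operatorname{wind}_{B_0}(C_D)$.
> 4. Set $C=\text{Route}(B_1,A)$, with $B_1$ now as the first family.
> 5. Return $\operatorname{wind}_{B_1}(C)$, computed in the weave $(A,B_1)$.

**Lemma 8.** *If $|A|=r\ge 2$, then $(A,B_1)$ is a connected weave with at most $12r^4$ crossings, and $1\le |B_1|\le r/2$.*

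*Proof.* The weave $(A,B_0)$ is connected, so the spanning tree of step 2 exists, and $1\le|D|\le r/2$. This weave has at most $2r^2$ crossings, so $C_D$ is a $B_0$-routing of size at most $2r^2$. By Lemma 4, $B_1$ is an $A$-routing of size at most $3(2r^2)^2=12r^4$, with one curve for each $d\in D$.

By Lemma 4(2), the curve that comes from $d$ runs through all rungs of every band of $B_0$ that crosses $d$. It therefore meets $d$ and all neighbors of $d$.

Each edge of the spanning tree has an endpoint in $D$, so its two endpoints are met by a common curve of $B_1$. Hence $B_1$ meets every band of $A$. By Observation 1, $(A,B_1)$ is a weave with at most $12r^4$ crossings, and we have just seen that it is connected. ∎

**Lemma 9.** *On a connected weave with $|A|=r$, Algorithm 1 returns an $A$-routing made of a single curve that meets every band of $A$. Its size is at most*
$$W(r)=2\,(36r^4)^{\lfloor\log_2 r\rfloor}.$$

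*Proof.* We use induction on $r$. For $r=1$, the claim follows from Lemma 7.

Let $r\ge2$. By Lemma 8 and the induction hypothesis, $C$ is a $B_1$-routing made of a single curve that meets every band of $B_1$. As $W$ is nondecreasing, its size is at most $W(\lfloor r/2\rfloor)$.

By Lemma 4, the output is a single curve and an $A$-routing of $(A,B_1)$, of size at most
$$3\cdot 12r^4\cdot W(\lfloor r/2\rfloor)\le W(r).$$
It runs through every $B_1$-rung, so it meets every band of $A$.

Finally, $B_1$ is an $A$-routing of $(A,B_0)$, and $B_0$ is an $A$-routing of $(A,B)$. Applying Observation 1 twice shows that the output is an $A$-routing of $(A,B)$ of the same size. ∎

**Theorem 10.** *Every orthogonal polyhedron with $n$ vertices, of any genus, has a grid unfolding with refinement $n^{O(\log n)}$. It can also be cut along $n^{O(\log n)}$ straight segments and unfolded into a simple polygon.*

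*Proof.* The standard weave is connected by Lemma 2. It has $v=O(n^3)$ crossings, and $|A|\le v$. Lemma 9 provides the routing required by Corollary 5, with $w\le W(v)$. So Theorem 3 applies with $m=9v^2W(v)=n^{O(\log n)}$. ∎

## A Omitted contents for Section 2

*Proof of Lemma 2.* The part of the weave inside each cell is nonempty and connected. Call two cells *linked* if these parts lie in the same component of the weave. Two cells that share a grid edge parallel to the $x$-axis or the $y$-axis lie on a common ring, so they are linked.

As $S$ is a connected manifold, it suffices to show that the two cells of every $z$-parallel grid edge $e$ are linked too. We treat these edges from highest to lowest.

Let $u$ be the upper endpoint of $e$. The cells around $u$ form a cycle. Walk along this cycle from one cell of $e$ to the other, without crossing $e$. Each step crosses a grid edge at $u$. That edge is either parallel to the $x$-axis or the $y$-axis, or it is the $z$-parallel edge going up from $u$, which has already been treated. So each step joins two linked cells, and the two cells of $e$ are linked. ∎

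## B Omitted contents for Section 3

We keep the passes $\pi_i$ and the staircase of copies $F_i$ from Section 3. The curve crosses each $x$-parallel or $y$-parallel grid edge at least once and at most $m$ times. It crosses no $z$-parallel grid edge.

*Proof of Theorem 3(a).* Put $M=m+1$ and $k=3M^2$. On each grid edge, move the points where the curve crosses it to distinct positions among $1/M,\dots,m/M$ of its length, keeping their order. Replace each pass by the straight chord with the same endpoints. The passes in a cell are disjoint, so their endpoints do not interleave, and the chords are disjoint as well.

Rescale a cell to the unit square. A chord and an endpoint of another chord span a nondegenerate triangle with vertices in $\frac1M\mathbb Z^2$. Its area is at least $1/(2M^2)$, and the chord has length at most $\sqrt2$. The distance between two disjoint segments is attained at an endpoint of one of them. Hence any two chords are at distance at least $1/(\sqrt2M^2)$.

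A tile has diameter $\sqrt2/(3M^2)$, which is smaller. So no closed tile meets two chords of its cell.

Let $R_i$ be the set of closed tiles of the cell of $\pi_i$ that meet the chord of $\pi_i$. These sets are disjoint, and each is connected in the adjacency graph. While some tile is unassigned, choose one that is adjacent to an assigned tile of the same cell, and add it to the set of that tile. Every cell has a pass, so the sets $R_i$ end up partitioning all the tiles. Each of them stays connected and inside its cell.

The chords of $\pi_i$ and $\pi_{i+1}$ share an endpoint on a grid edge. At that point, a tile of $R_i$ is adjacent to a tile of $R_{i+1}$ across the grid edge. Take a spanning tree of each $R_i$, and add one such adjacency for each $i<t$.

This gives a spanning tree of all the tiles. Its layout places $R_i$ inside $F_i$, so no two tiles overlap. ∎

*Proof of Theorem 3(b).* Divide each crossed grid edge into segments, called *lanes*, one for each point where the curve crosses it, in the same order. Let $Q_i$ be the convex hull of the two lanes of $\pi_i$.

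We first check that these polygons tile each cell. In an $x$-cell or a $y$-cell, the passes match the lanes of two opposite sides in order, so the claim is clear.

Draw a $z$-cell so that turns from the horizontal to the vertical direction are left turns. Every pass then has one end on the left or bottom side, and the other on the top or right side. These two pairs of sides form two paths from the top left corner to the bottom right corner. The passes are disjoint, so they match the lanes of these two paths in order. Hence the polygons $Q_i$ tile this cell too.

It also follows that, when a pass turns around a corner, one of its lanes contains that corner if and only if the other does. Consequently, $Q_i$ meets the two sides crossed by $\pi_i$ exactly in its lanes.

Place $Q_i$ in $F_i$. Then $Q_i$ and $Q_{i+1}$ meet exactly in their common lane. In the staircase, two copies $F_i$ and $F_j$ with $j\ge i+2$ meet only if $j=i+2$ and $\pi_{i+1}$ turns. They then meet in one point, the corner around which $\pi_{i+1}$ turns.

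If $Q_i$ contains this corner, then so do both lanes of $\pi_{i+1}$. The corner is then a common vertex of three consecutive polygons, glued along these two lanes, with total angle at most $270^\circ$.

The chain $Q_1,\dots,Q_t$ therefore has no contacts other than those imposed by its gluings, and its union is a simple polygon. The cuts are the boundaries between the polygons $Q_i$ within each cell, the $z$-parallel grid edges, and the one lane at which the curve was opened. These are $O(mn^3)$ straight segments. ∎
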